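\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[Bilinear Hilbert transform along the parabola]{The bilinear Hilbert transform along the parabola in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bilinear Hilbert transform on $\R^2$ in which both functions are translated along the parabola is bounded from $L^p\times L^q$ to $L^r$ for $2<p,q<\infty$, $1<r<2$ and $1/p+1/q=1/r$. This bilinear singular Radon transform has an exact quadratic modulation symmetry. The bounds extend uniformly to all quadratic curves and, for odd kernels, to all quadratic surfaces.
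\end{abstract}

\maketitle

\section{Introduction}

The Hilbert transform along the parabola $\gamma(t)=(t,t^2)$, first estimated by Fabes \cite{Fa}, is the basic example of a singular Radon transform; see \cite{SW, CNSW} for the theory that grew out of it. The bilinear Hilbert transform, bounded by Lacey and Thiele \cite{LT1, LT2}, is the basic example of a modulation invariant bilinear singular integral. The two theories rest on opposite principles. Curvature gives decay at high frequencies, whereas modulation invariance means that no frequency can be called high.

A bilinear theory along curves was begun by Li \cite{Li}, who treated the principal value of $\int f(x-t)g(x-t^d)\dd t/t$ on the line. Lie \cite{Lie1} and Guo and Xiao \cite{GX} passed to general non-flat curves, and Li and Xiao \cite{LX} to polynomials. Guo and Xiao put forward multilinear singular integrals along curves and surfaces as the general object of study, and triangular and multilinear versions have since been settled \cite{CDR, HL, GLZ}. In these works the coordinates of the curve are shared out among the functions. This destroys the modulation invariance, and each proof turns on an estimate that decays like a power of the frequency.

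Hybrid operators, in which a linear modulation symmetry survives, were treated by Gaitan and Lie \cite{GL} and by Benea, Bernicot and Lie \cite{BBL}. Very recently Lie \cite{Lie3} bounded the operator with integrand $f(x-t)g(x+at+bt^2)/t$, which has an approximate quadratic symmetry. He describes this as a step towards multilinear operators with an exact one.

In this paper each function sees the whole curve. For $\beta\in\R\setminus\{0,1\}$ and Schwartz functions $f,g$ on $\R^2$ we consider
\begin{equation}\label{H}
H_\beta(f,g)(x)=\mathrm{p.v.}\int_\R f(x-\gamma(t))\,g(x-\beta\gamma(t))\,\frac{\mathrm{d}t}{t}\qquad(x\in\R^2).
\end{equation}
This is the direct common generalization of the operators of Fabes and of Lacey and Thiele. Besides two linear modulation symmetries it has an exact quadratic one. For instance,
\[
H_{-1}\big(e^{i\lambda(x_1^2+x_2)}f,\ e^{i\lambda(x_1^2-x_2)}g\big)=e^{2i\lambda x_1^2}H_{-1}(f,g)\qquad(\lambda\in\R).
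\]
So the oscillatory part of the multiplier yields no decay, and linear wave packets are not adapted to the problem. To our knowledge no $L^p$ bound for \eqref{H} was known. Hsu and Lie \cite{HsL} note that the polynomial Carleson operator \cite{Lie2} was, at the time of their writing, the only operator understood in the presence of such a symmetry. Two later preprints \cite{OA1, OA2} announce bounds for the triangular and trilinear Hilbert transforms. They concern flat configurations, and we use neither.

Our proof has two parts. In Section \ref{main} we show that a single scale of \eqref{H} is small unless the functions correlate with the quadratic phases that generate the symmetries. Such a dichotomy goes back to Li's $\sigma$-uniformity. We use Bergelson's differencing \cite{Be} and the degree lowering of Peluse and Prendiville \cite{PP}. Ordinary degree lowering stalls here because of the modulation invariance, and we get past this by differencing along the shears that preserve the parabola. We also need a sum-product argument, modelled on the Katz--Tao lemma \cite{BKT}, to exclude approximate derivations of $\R$.

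In Section \ref{tree} we sum the scales. The outline, a power gain set against a logarithmic loss in the number of frequencies, is that of Fefferman \cite{Fe}, Bourgain \cite{Bo} and Lie \cite{Lie2}. The frequencies are chosen by an energy increment, as in \cite{Ta2}. The usual combinatorics of tiles is replaced by the operator monotonicity of the logarithm (Lemma \ref{entropy}). This use of a monotone spectral quantity was prompted by the energies employed for entangled forms in \cite{Ko} and, as we understand it, in \cite{OA1}.

\smallskip
{\it Notations:} We write $e(s)=e^{2\pi is}$, $\partial_k\Phi(y)=\Phi(y+k)-\Phi(y)$ and $\Delta_k\Phi(y)=\Phi(y)\overline{\Phi(y+k)}$. For $k\in\R^s$ we put $\Delta_k=\Delta_{k_1}\cdots\Delta_{k_s}$, and the Gowers norm is given by $\|\Phi\|_{U^s}^{2^s}=\iint\Delta_k\Phi(y)\dd y\dd k$. The constants $c,C>0$ and those implicit in $\lesssim$ may change from line to line. They may depend on the slopes, the exponents and the radius of a ball containing the supports.

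\section{Statement of theorems}

\begin{theorem}\label{T1}
Let $\beta\in\R\setminus\{0,1\}$, $2<p,q<\infty$, $1<r<2$ and $1/p+1/q=1/r$. Then
\[
\|H_\beta(f,g)\|_{L^r(\R^2)}\le C\|f\|_{L^p(\R^2)}\|g\|_{L^q(\R^2)}.
\]
The same holds, uniformly, for the truncations of \eqref{H} to $R_1<|t|<R_2$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\beta,p,q,r$ be as above. Let $P:\R^n\to\R^d$ be a polynomial map of degree at most $2$ with $P(0)=0$, and let $\Omega\in L^1(S^{n-1})$ be odd. Then
\[
\bigg\|\int_{R_1<|t|<R_2}f(x-P(t))g(x-\beta P(t))\frac{\Omega(t/|t|)}{|t|^n}\dd t\bigg\|_{r}\le C\|\Omega\|_1\|f\|_p\|g\|_q,
\]
where $C$ depends only on $\beta,p,q$.
\end{theorem}

The single scale result reads as follows. Fix distinct reals $a_1,a_2,a_3$ and put
\[
I(f_1,f_2,f_3)=\int_{\R}\int_{\R^2}\prod_{i=1}^3f_i(x+a_i\gamma(t))\dd x\dd t .
\]
A \emph{chirp} is a function $e(\xi_1x_1+\xi_2x_2+\xi_3x_1^2)$ with $\xi\in\R^3$. Let $\|f\|_u$ be the supremum of $|\int f\chi|$ over all chirps $\chi$.

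\begin{theorem}\label{T3}
There is $c>0$ such that, for functions supported in a fixed ball,
\begin{align}
|I(f_1,f_2,f_3)|&\lesssim\|f_1\|_2\|f_2\|_2\|f_3\|_\infty^{1-c}\|f_3\|_u^{c},\label{I1}\\
|I(f_1,f_2,f_3)|&\lesssim\|f_1\|_2^{1-c}\|f_1\|_u^{c}\|f_2\|_2\|f_3\|_\infty.\label{I2}
\end{align}
The same holds after any permutation of the indices.
\end{theorem}

\begin{remark}
(1) The range of exponents is that of \cite{LT1}, and the case $P(t)=t$ of Theorem \ref{T2} is the theorem of that paper. We do not reach the boundary point $L^2\times L^2\to L^1$.

(2) Our proof of Theorem \ref{T3} uses that the curve is quadratic and that the three translations are proportional. We make no claim for curves of higher degree.
\end{remark}

\section{Preliminaries}

Adding a constant to all the $a_i$ does not change $I$, so we may take any one of them to be $0$. Let $b_1=a_2-a_3$, $b_2=a_3-a_1$ and $b_3=a_1-a_2$. Then $\sum b_i=\sum a_ib_i=0$ and $\kappa=\sum a_i^2b_i\ne0$. Let $d_1=-d_2=\kappa/(a_2-a_1)$ and $d_3=0$. For $\theta\in\R^3$ put
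\[
e^i_\theta(x)=e\big(b_i(\theta_1x_1+\theta_2x_2+\theta_3x_1^2)+d_i\theta_3x_2\big).
\]
For each $i$ these are exactly the chirps, and
\begin{equation}\label{inv}
\prod_{i=1}^3e^i_\theta(x+a_i\gamma(t))=1.
\end{equation}
We drop the superscript when it is clear from the slot that a function occupies.

A \emph{tile} of generation $j$ is a rectangle $Q=2^{-j}[n_1,n_1+1)\times4^{-j}[n_2,n_2+1)$ with $n_1,n_2\in\mathbb Z$. Let $U=[0,1)^2$, and let $A_Q:U\to Q$ be the parabolic dilation followed by a translation. Then $e_\theta^i\circ A_Q$ is a constant multiple of $e^i_{\theta^Q}$, where
\[
\theta^Q=\big(2^{-j}(\theta_1+2^{1-j}n_1\theta_3),\,4^{-j}\theta_2,\,4^{-j}\theta_3\big).
\]
Write $|\theta|_Q=|\theta^Q|$. If $Q'\subset Q$ lies $l$ generations below $Q$ (has \emph{depth} $l$), then
\begin{equation}\label{growth}
4^{-l}|\theta|_Q\lesssim|\theta|_{Q'}\lesssim2^{-l}|\theta|_Q .
\end{equation}
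Let $\E_l$ be the conditional expectation on the subtiles of $U$ of depth $l$. Let $P_{\theta,l}=e_\theta\E_l\overline{e_\theta}$, an orthogonal projection on $L^2(U)$ which increases with $l$. By \eqref{growth} and van der Corput's lemma,
\begin{equation}\label{PP}
\|P_{\theta,l}-P_{\theta',l}\|\lesssim2^{-l}|\theta-\theta'|,\qquad \|P_{\theta,l}P_{\theta',l}\|\lesssim2^{l}|\theta-\theta'|^{-1/2}.
\end{equation}

We quote four standard facts.

(A) Convolution with arc length on a compact piece of a parabola maps $L^{3/2}$ to $L^3$ \cite{Lit}, hence $L^q$ to $L^{2q}$ for $q\ge3/2$.

(B) (Box inequality.) Let $\tau=(\tau_1,\dots,\tau_s)$ range over a product of bounded sets, and let each $B_j$ be bounded and independent of $\tau_j$. With $\mathcal C$ denoting conjugation and $\tau^\omega=(\tau_j^{\omega_j})_j$, repeated use of the Cauchy--Schwarz inequality gives
\[
\Big|\int\Phi\prod_jB_j\dd\tau\Big|^{2^s}\lesssim\iint\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Phi(\tau^\omega)\dd\tau^0\dd\tau^1 .
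\]

(C) A \emph{$K$-approximate group} in a locally compact abelian group is a symmetric, open, precompact set $H$ such that $H+H$ is covered by $K$ translates of $H$. Suppose a precompact measurable set $S$ has $|S|\le K$ and additive energy $\|1_S*1_S\|_2^2\ge1/K$, where $K\geq2$. The Balog--Szemer\'edi--Gowers theorem gives a $K^C$-approximate group $H$, with $|H|\le K^C$, a translate of which meets $S$ in measure at least $K^{-C}$ \cite[Section 5]{Ta1}. (The openness of $S$ assumed there is removed by regularity of Haar measure.) Ruzsa's covering lemma says that $H$ is covered by $|H+S|/|S|$ translates of $S-S$.

(D) The functions $s/(s+\epsilon)$ and $\log(1+s)$ are operator monotone on $[0,\infty)$. They are Lipschitz in operator norm, with constants $1/\epsilon$ and $1$.

\begin{lemma}\label{flat}
Let $f_1,f_2$ and $h:\R\to\mathbb C$ have supports in fixed balls, and let $f_3(x)=h(x_1)$. Then

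{\rm(a)} $|I|\lesssim\|f_1\|_2\|f_2\|_2\sup_\varphi|\int h\,e(\varphi)|$, where $\varphi$ runs over real polynomials of degree at most $2$;

{\rm(b)} $|I|\lesssim\|f_1\|_u^{1/3}\|f_1\|_2^{2/3}\|f_2\|_2\|h\|_2$;

{\rm(c)} if a factor $e(\lambda t^3)$ is inserted in $I$, the result is $O(|\lambda|^{-1/8}\|f_1\|_2\|f_2\|_2\|h\|_\infty)$.
\end{lemma}

\begin{proof}
Take $a_3=0$, and let $\tilde f_i$ be the Fourier transform in the second variable. Then
\[
I=\iiint\tilde f_1(m+a_1t,\xi)\tilde f_2(m+a_2t,-\xi)h(m)e((a_1-a_2)\xi t^2)\dd m\dd t\dd\xi .
\]
Put $\xi=-d_1\theta_3$, so that the phase equals $\theta_3\sum b_i(m+a_it)^2$. Fourier inversion gives $I=C\iint F_1F_2F_3\dd\theta_1\dd\theta_3$, where
\[
F_i=\int f_i\,e^i_{(\theta_1,0,\theta_3)}\quad(i=1,2),\qquad F_3=\int h(m)e(b_3(\theta_1m+\theta_3m^2))\dd m .
\]
By Plancherel's theorem $\|F_i\|_2\lesssim\|f_i\|_2$ for $i=1,2$, and by the Strichartz inequality \cite{St} $\|F_3\|_6\lesssim\|h\|_2$. H\"older's inequality with exponents $(2,2,\infty)$ and $(3,2,6)$ gives (a) and (b).

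For (c), fix $\xi$ and insert a smooth cutoff in $t$. We get a bilinear form in $\tilde f_1,\tilde f_2$. The fourth power of its norm is at most the integral, over the vertices of rectangles with sides $x,y$, of the alternating product of its kernel. For fixed $m,x,y$ the four factors $h$ do not depend on $t$, and the phase is linear in $t$ with slope comparable to $\lambda xy$. The integral is thus $O(\|h\|_\infty^4\iint\min(1,|\lambda xy|^{-1})\dd x\dd y)=O(\|h\|_\infty^4|\lambda|^{-1/2})$. Now integrate in $\xi$.
\end{proof}

Next we localize the operator to tiles without losing any cancellation.

\begin{lemma}\label{local}
There are $\psi\in C_0^\infty(\R\setminus\{0\})$ and $\mathfrak a\in C_0^\infty(\R^3)$ such that $\sum_j2^j\psi(2^jt)=1/t$, $\int\mathfrak a(x,t)\dd x=\psi(t)$, all $x+a_i\gamma(t)$ lie in $U$ on the support of $\mathfrak a$, and
\[
L(f_1,f_2,f_3)=\iint\prod_{i=1}^3f_i(x+a_i\gamma(t))\,\mathfrak a(x,t)\dd x\dd t
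\]
vanishes whenever two of the $f_i$ are multiples of $e^i_\theta$ with the same $\theta$.
\end{lemma}

\begin{proof}
Let $E_i=e(-a_i\xi\cdot\gamma(t))$. By \eqref{inv} the vanishing amounts to $\int\widehat{\mathfrak a}(\xi,t)E_i\dd t=0$ for all $\xi$ and $i$. Put $p=-2\pi i\xi\cdot\gamma'(t)$ and $q=\partial_tp$. Then $\partial_t^mE_i=h_m(a_ip,a_iq)E_i$, where the polynomial $h_m$ is homogeneous of degree $m$ when $p,q$ have weights $1,2$. The module $\mathbb C[p,q]^3$ is Noetherian. Hence there are $M$ and polynomials $\alpha_m(p,q)$ with
\[
\partial_t^ME_i=\sum_{m<M}\alpha_m\,\partial_t^mE_i\qquad(i=1,2,3).
\]
Taking homogeneous components, we may assume $\alpha_m(0,0)=0$.

Start with any odd $\psi$ giving the partition of $1/t$. Replacing $\psi(t)$ by $(\psi(t)-2^{m+1}\psi(2t))/(1-2^m)$ preserves the partition and all vanishing moments, and kills the $m$th moment. So we may assume $\psi=\Psi^{(M)}$ with $\Psi\in C_0^\infty$ and, after a dyadic dilation, that $\Psi$ is supported very near $0$. Let $\chi$ be a bump of integral $1$ near the centre of $U$. Then
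\[
\widehat{\mathfrak a}(\xi,t)=\widehat\chi(\xi)\Big(\Psi^{(M)}-\sum_{m<M}(-1)^{M-m}\partial_t^m(\alpha_m\Psi)\Big)
\]
has the required properties, as integration by parts shows.
\end{proof}

\begin{lemma}\label{osc}
For rectangles $R,R'\subset U$ with sides parallel to the axes, and with the slots in any order,
\begin{align}
|L(1_Re_\theta,1_{R'}e_{\theta'},u)|&\lesssim|\theta-\theta'|^{-1/4}\|u\|_\infty,\label{cross}\\
|L(e_\theta,v,w)|&\lesssim(\|P_{\theta,l}v\|_2+2^{-l/2}\|v\|_2)\|w\|_2.\label{smooth}
\end{align}
\end{lemma}

\begin{proof}
In \eqref{cross} we may take $\theta'=0$ and $a_3=0$. If $e^1_\theta$ has coefficients $\xi$, the phase is a quadratic in $t$ with coefficients $a_1(\xi_1+2\xi_3x_1)$ and $a_1\xi_2+a_1^2\xi_3$. For $|\theta|\geq1$ one of these is $\gtrsim|\theta|^{1/2}$, except for $x$ in a set of measure $O(|\theta|^{-1/2})$. For each $x$ the variable $t$ runs over $O(1)$ intervals, and van der Corput's lemma applies.

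In \eqref{smooth} we may take $\theta=0$. Then $L(1,v,w)=\int v\,Sw$, where $S$ averages along a parabola with a smooth amplitude. It maps $L^2$ to the Sobolev space $H^{1/2}$, so $\|(1-\E_l)Sw\|_2\lesssim2^{-l/2}\|w\|_2$.
\end{proof}

\section{The main estimates}\label{main}

In this section we prove Theorem \ref{T3}. The main step is the bounded case.

\begin{proposition}\label{bounded}
Let $|f_i|\le1$, with supports in a fixed ball. If $|I(f_1,f_2,f_3)|\ge\epsilon$, where $0<\epsilon<1/2$, then $\|f_i\|_u\ge\epsilon^C$ for each $i$.
\end{proposition}

In Parts 1--3 a number is \emph{substantial} if it is at least $\epsilon^C$, and \emph{moderate} if its modulus is at most $\epsilon^{-C}$. We write $X\approx Y$ if $X-Y$ is moderate. A set is substantial if its measure is, and a statement holds for \emph{many} values of a variable if it holds on a substantial set. Spatial variables and differencing parameters range over bounded sets, while frequencies are unrestricted. We often use the following form of the pigeonhole principle.

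\smallskip
(P) If $\xi\approx\xi'$ on a substantial set, we may shrink the set and add a moderate constant to $\xi'$ so that $|\xi-\xi'|$ is below any given substantial threshold. A substantial lower bound for a Lipschitz function of $\xi$ then persists at $\xi'$.

\subsection{Part 1: approximate derivations}

The equation in the next lemma is solved by every derivation of the field $\R$, so it cannot be analysed by linear algebra alone.

\begin{lemma}\label{deriv}
Let $G$ be measurable on $W\subset\R$. Suppose that $\Gamma=\{(w,v):w\in W,\ |v-G(w)|\le1\}$ lies in a translate of a $K$-approximate group $H\subset\R^2$, with $K$ and $|H|$ moderate. Let $A,B$ be measurable, and suppose that
\[
xy\in W,\qquad G(xy)\approx yA(x)+xB(y)
\]
for many $(x,y)$. Then there is $\alpha\in\R$ with $A(x)\approx\alpha x$ for many of these pairs.
\end{lemma}

\begin{proof}
Let $Z$ be the set of pairs. We may assume that $|x|$ and $|y|$ are substantial on $Z$, and we note that $W$ is substantial. By the Cauchy--Schwarz inequality there are $x_0$ and a substantial compact set $X$ such that the intersection of sections $Z_x\cap Z_{x_0}$ is substantial for each $x\in X$. We may assume that $A$ is bounded on $X$, with no control of the bound. For $\rho=x/x_0\in Y=X/x_0$ put $D(\rho)=(A(x)-\rho A(x_0))/x_0$. It suffices to show that $D(\rho)$ is moderate. Eliminating $B(y)$ gives
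\begin{equation}\label{dil}
G(\rho w)\approx\rho G(w)+D(\rho)w\qquad\text{for }w\in x_0(Z_x\cap Z_{x_0}).
\end{equation}

Call a linear map $M$ of $\R^2$ \emph{tame} if $MH$ is covered by a moderate number of translates of $H$. Boundedly many sums, differences and products of tame maps are tame. Let $N(w,v)=(0,w)$, so $N^2=0$.

\emph{The map $\rho+D(\rho)N$ is tame.} Let $\Gamma_\rho$ be the part of $\Gamma$ over the set in \eqref{dil}. It is mapped into a moderate number of translates of $\Gamma$. By Ruzsa's lemma, $H$ is covered by a moderate number of translates of $\Gamma_\rho-\Gamma_\rho$. The claim follows.

\emph{If $\delta N$ is tame, then $\delta$ is moderate.} If $V$ is a vertical section of $H$, then $|V||W|\le|H+H|$, so $|V|$ is moderate. The set $\delta NH$ is a vertical set of length at least $|\delta||W|$, and it is covered by a moderate number of translates of such sections.

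Let $\nu$ be the image of Lebesgue measure on $Y\times Y$ under multiplication. Plancherel's theorem gives $|\widehat\nu(\xi)|\le|Y||\xi|^{-1/2}$. The function with Fourier transform $|\widehat\nu|^4$ is therefore H\"older continuous with moderate constant. It is substantial at $0$, so it is positive on $[-u_0,u_0]$ for some substantial $u_0\le1$. Every $u$ in this interval thus has the form $\rho_1\rho_2+\rho_3\rho_4-\rho_5\rho_6-\rho_7\rho_8$ with $\rho_j\in Y$. This gives a bounded function $E$ on $[-u_0,u_0]$ such that each $u+E(u)N$ is tame. By the second claim,
\[
E(u+v)\approx E(u)+E(v),\qquad E(u_0^2)\approx2u_0E(u_0),\qquad E(\rho u)\approx\rho E(u)+uD(\rho),
\]
whenever the arguments lie in the interval.

Put $\lambda=E(u_0)/u_0$, $\tilde E(u)=E(u)-\lambda u$ and $S=\sup_{[0,u_0]}|\tilde E|<\infty$. We have $2\tilde E(u)\approx\tilde E(2u)$ for $0\le u\le u_0/2$, and $\tilde E(u)\approx-\tilde E(u_0-u)$ for $u_0/2\le u\le u_0$. So $S$ exceeds $S/2$ by a moderate amount, and $S$ is moderate. The second relation now shows that $\lambda$ is moderate, and hence $E$ is moderate on $[-u_0,u_0]$. The third relation, with a substantial $u$, shows that $D(\rho)$ is moderate.
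\end{proof}

\subsection{Part 2: the third function is a character on vertical lines}

Take $a_3=0$ and write $x=(m,y)$. For bounded $f,g$ with bounded supports, put
\[
F(m,y,t)=f(x+a_1\gamma(t))g(x+a_2\gamma(t)),\qquad V(m,\xi)=\iint F(m,y,t)e(\xi y)\dd y\dd t .
\]
The function $V$ is bounded, and Lipschitz in $\xi$. For $\sigma=(k,l)\in\R^2$ write $\sigma(m)=k+lm$. The shear symmetry of the parabola is the identity
\begin{equation}\label{shear}
F^\sigma(m,y,t):=F(m,y+\sigma(m),t+l/2)=f^\sigma(x+a_1\gamma(t))\,g^\sigma(x+a_2\gamma(t)).
\end{equation}
Here $f^\sigma(z)=f(z_1+a_1l/2,\,z_2+k+lz_1+a_1l^2/4)$, and $g^\sigma$ is defined in the same way with $a_2$.

\begin{lemma}\label{base}
Let $\xi$ be a real measurable function on a set $E$ with $|E|\ge\epsilon$, and let $|V(m,\xi(m))|\ge\epsilon$ on $E$. Then there is $\xi_0\in\R$ with $\xi(m)\approx\xi_0$ for many $m\in E$.
\end{lemma}

\begin{proof}
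\textbf{Step 1}: By \eqref{shear},
\[
\int_E|V(m,\xi(m))|^2\dd m=\frac12\int I\big(f\overline{f^\sigma},\ g\overline{g^\sigma},\ 1_Ee(-\xi(m)\sigma(m))\big)\dd\sigma .
\]
By Lemma \ref{flat}(a) there are a substantial bounded set $S$ and polynomials $\varphi_\sigma$ of degree at most $2$, depending measurably on $\sigma$, such that
\begin{equation}\label{lines}
\Big|\int_Ee\big(\xi(m)(k+lm)-\varphi_\sigma(m)\big)\dd m\Big|\quad\text{is substantial for }\sigma\in S .
\end{equation}

\textbf{Step 2}: In this step and the next, $x$ and $y$ denote real increments. Put
\[
\Xi(w,v)=\int_Se(kv_1+lv_2-\varphi_\sigma''w)\dd\sigma\qquad(w\in\R,\ v\in\R^2).
\]
Bound \eqref{lines} by the $U^2$ norm and integrate its fourth power over $S$. For many $(m,x,y)$ we find that $m,m+x,m+y,m+x+y\in E$ and that $|\Xi(xy,v)|$ is substantial at $v=(\partial_x\partial_y\xi(m),\partial_x\partial_y(m\xi)(m))$.

For each $w$ the function $\Xi(w,\cdot)$ is Lipschitz and has bounded $L^2$ norm. So it exceeds a given substantial threshold on only a moderate number of cells of a fine lattice. Choose for each $w$ the most popular cell. We obtain a measurable $G=(G_1,G_2)$ on a set $W$ such that $|\Xi(w,G(w))|$ is substantial on $W$ and
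\begin{equation}\label{good}
xy\in W,\qquad\partial_x\partial_y\xi(m)\approx G_1(xy),\qquad\partial_x\partial_y(m\xi)(m)\approx G_2(xy)
\end{equation}
for many $(m,x,y)$. Call these triples \emph{good}. After discarding a small proportion of them, we may assume that $|x|$ and $|y|$ are substantial, that $G$ is bounded, and that each $w\in W$ has many $(m,x)$ with $(m,x,w/x)$ good. Then $W$ is substantial, and so is the set of good triples over any substantial subset of $W$.

Let $W'\subset W$ be substantial. For a suitable unimodular $u$, the quantity
\[
\int_S\Big|\int_{W'}u(w)e(kG_1(w)+lG_2(w)-\varphi''_\sigma w)\dd w\Big|\dd\sigma
\]
is substantial. Bound the inner integral by the $U^2$ norm, and majorize $1_S$ by a nonnegative function with Fourier support in the unit ball. It follows that many quadruples $w_1+w_2=w_3+w_4$ in $W'$ satisfy $|G(w_1)+G(w_2)-G(w_3)-G(w_4)|\le1$. So the graph of $\lfloor G_j\rfloor$ over $W'$ has substantial additive energy in $\R\times\mathbb Z$. Apply (C) for $j=1$ and then for $j=2$, shrinking $W$ each time, and add $\{0\}\times(-3,3)$ to the resulting approximate groups. Both $G_1$ and $G_2$ now satisfy the hypothesis of Lemma \ref{deriv}.

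\textbf{Step 3}: The product rule for differences and \eqref{good} give, for good triples,
\begin{equation}\label{prod}
G_2(xy)\approx(m+x+y)G_1(xy)+y\,\partial_x\xi(m)+x\,\partial_y\xi(m).
\end{equation}
Choose $m,m'$, with $|m-m'|$ substantial, such that $(m,x,y)$ and $(m',x,y)$ are both good for many $(x,y)$. Subtracting the two instances of \eqref{prod} gives a relation $G_1(xy)\approx yA(x)+xB(y)$. Apply Lemma \ref{deriv} and then fix $y$. We get $\mu\in\R$ with $G_1(w)\approx\mu w$ on a substantial subset of $W$.

Now fix $m$ such that many good triples $(m,x,y)$ lie over this subset. For them \eqref{prod} reads
\[
G_2(xy)\approx y\big(\partial_x\xi(m)+\mu(m+x)x\big)+x\big(\partial_y\xi(m)+\mu y^2\big).
\]
A second use of Lemma \ref{deriv} shows that $\xi\approx p$ on a substantial set $E'\subset E$, for some real polynomial $p(m)=p_2m^2+p_1m+p_0$.

\textbf{Step 4}: By (P) we may assume that $|V(m,p(m))|\ge\epsilon/2$ on $E'$. Step 1, applied to $p$ and $E'$, shows that $\|1_{E'}e(lp_2m^3)\|_{U^3}$ is substantial for many $l$. The eighth power of this norm, integrated in $l$ against a smooth bump, is $O(\int\min(1,|p_2x_1x_2x_3|^{-1})\dd x)=O(|p_2|^{-1/2})$. So $p_2$ is moderate, and by (P) we may assume $p_2=0$.

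For a suitable $h$ with $|h|=1_{E'}$, the number $I(f,g,h(m)e(p(m)y))$ is substantial. We have
\[
\sum_ib_i\,p(m+a_it)(y+a_it^2)=\kappa p_1t^3 .
\]
So, after multiplying $f$ and $g$ by unimodular factors, this number has the form in Lemma \ref{flat}(c) with $\lambda=\kappa p_1/b_3$. Hence $p_1$ is moderate.
\end{proof}

\subsection{Part 3: degree lowering}

\begin{lemma}\label{pet}
Under the hypotheses of Proposition \ref{bounded}, $\int\|f_i(m,\cdot)\|_{U^7}^{2^7}\dd m$ is substantial for each $i$.
\end{lemma}

\begin{proof}
By symmetry take $i=2$ and $a_3=0$. Insert a smooth cutoff in $t$. Apply the Cauchy--Schwarz inequality three times, with increments $s_1,s_2,s_3$ of $t$, holding fixed in turn $x$, $x+a_1\gamma(t)$ and $x+a_1\gamma(t+s_1)$. The first step removes $f_3$, and the second removes one copy of $f_1$. The two copies of $f_1$ then left are evaluated at points differing by $(0,2a_1s_1s_2)$, so the third step removes both.

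Eight copies of $f_2$ remain. After a translation of the spatial variable, depending on $t$ and $s$, they are evaluated at the points
\[
(m+u_\omega(s),\ y+v_\omega(s)+\lambda_\omega t),\qquad\lambda_\omega=2a_2\omega_1s_1+2(a_2-a_1)(\omega_2s_2+\omega_3s_3),
\]
where $\omega\in\{0,1\}^3$. Choose $s$ so that the integral in $(m,y,t)$ and all the gaps between the $\lambda_\omega$ are substantial. For fixed $m$ we have an average over a linear pattern with eight terms. Expand the cutoff in $t$ into characters, and absorb these into two factors with $\omega\ne0$. Seven more applications of the Cauchy--Schwarz inequality bound the average by a moderate multiple of $\|f_2(m+u_0(s),\cdot)\|_{U^7}$.
\end{proof}

Let $\mathcal D_m(y)=\int F(m,y,t)\dd t$, with $F$ as in Part 2.

\begin{lemma}\label{lower}
If $s\ge3$ and $\int\|\mathcal D_m\|_{U^s}^{2^s}\dd m\ge\epsilon$, then $\int\|\mathcal D_m\|_{U^{s-1}}^{2^{s-1}}\dd m$ is substantial.
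\end{lemma}

\begin{proof}
Let $n=s-2$. Since $\|\Phi\|_{U^2}^2\le\|\widehat\Phi\|_\infty\|\Phi\|_2$, there are a substantial set $Z\subset\R\times\R^n$ and a measurable function $\xi$ such that
\begin{equation}\label{corr}
\Big|\int\Delta_k\mathcal D_m(y)e(\xi(m,k)y)\dd y\Big|\quad\text{is substantial for }(m,k)\in Z .
\end{equation}
Write $k=\tau(m)=(\tau_1(m),\dots,\tau_n(m))$. Here $\tau_1$ ranges over a large fixed square in $\R^2$, and $\tau_j=(k_j,0)$ for $j\ge2$. Integrate \eqref{corr} in $m$ and $\tau$. One factor of $\Delta_k\mathcal D_m(y)$ is, up to conjugation,
\[
\mathcal D_m(y+k_1+\dots+k_n)=\int F^{\tau_1+\dots+\tau_n}(m,y,t)\dd t,
\]
and every other factor is independent of some $\tau_j$. Apply (B) for fixed $(m,y,t)$, and then H\"older's inequality. By \eqref{shear}, for many $(\tau^0,\tau^1)$ the modulus of
\[
I\big(f',g',h(m)e(\xi^*(m)y)\big),\qquad\xi^*(m)=\sum_{\omega\in\{0,1\}^n}(-1)^{|\omega|}\xi(m,\tau^\omega(m)),
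\]
is substantial. Here $f'$ and $g'$ are products of sheared copies of $f$ and $g$ and their conjugates, $|h|\le1$, and $h(m)=0$ unless $(m,\tau^0(m))\in Z$.

By Lemma \ref{base}, for many $(\tau^0,\tau^1,m,m')$ we have $(m,\tau^0(m))\in Z$ and $\xi^*(m)\approx\xi^*(m')$, with $|m-m'|$ substantial. Change variables from $\tau_1^0$ to $(k_1,k_1')=(\tau_1^0(m),\tau_1^0(m'))$; the Jacobian is $|m-m'|$. Now fix $\tau^1$, $m'$ and $k_1'$. Then $\xi^*(m')$ is independent of $k_1$, and each term of $\xi^*(m)$ with $\omega_j=1$ is independent of $k_j$. Hence, for many $(m,k)\in Z$,
\[
\xi(m,k)\approx\sum_{j=1}^nA_j(m,k),\qquad A_j\text{ independent of }k_j .
\]
By (P) we may replace $\xi$ by this sum in \eqref{corr}. Square, integrate over all $k$, and write the second copy of $y$ as $y+k_0$. In the resulting integral the only factor that depends on all of $k_0,\dots,k_n$ is $\mathcal D_m(y+k_0+\dots+k_n)$. By (B), $\|\mathcal D_m\|_{U^{n+1}}$ is substantial for many $m$.
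\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Take $a_3=0$, $f=f_1$ and $g=f_2$. The number $I(f,g,\overline{\mathcal D})=\|\mathcal D\|_2^2$ is substantial. By Lemma \ref{pet} and five applications of Lemma \ref{lower}, $\|\mathcal D_m\|_{U^2}$ is substantial for many $m$. So $|V(m,\xi(m))|$ is substantial for many $m$ and some $\xi$. By Lemma \ref{base} and (P) we may take $\xi$ to be a constant $\xi_0$. Thus $I(f,g,h(m)e(\xi_0y))$ is substantial for some bounded $h$. Remove $e(\xi_0y)$ by \eqref{inv} and apply Lemma \ref{flat}(b). This shows that $\|f_1\|_u$ is substantial, and the other cases follow by symmetry.
\end{proof}

\subsection{Part 4: unbounded functions}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $(X_p)$ be the assertion that, for some $c>0$ and with the slots in any order,
\[
|I(v,g,h)|\lesssim\|v\|_p^{1-c}\|v\|_u^c\|g\|_\infty\|h\|_\infty .
\]
Proposition \ref{bounded} is $(X_\infty)$. By (A), $I$ is bounded on $L^{3/2}\times L^{3/2}\times L^\infty$, and bilinear interpolation gives \eqref{I1}.

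Let $\|v\|_p=1$ and $\|v\|_u=\eta$, and truncate $v$ at height $\eta^{-1/(p-1)}$. The discarded part has $L^1$ norm at most $\eta$. So $(X_\infty)$ gives $(X_p)$ for all large $p$.

We claim that $(X_{2q})$ implies $(X_q)$ for $q\ge2$. Let $\|v\|_q=1$, $|g|,|h|\le1$ and $|I(v,g,h)|=\epsilon$. Let $\mathcal D$ be the function representing $I(v,g,\cdot)$. Then $\|\mathcal D\|_{2q}\lesssim1$ by (A), and $I(v,g,\overline{\mathcal D})\gtrsim\epsilon^2$. The function representing $I(\cdot,g,\overline{\mathcal D})$ has $L^1$ norm $O(\|\mathcal D\|_u^c)$ by $(X_{2q})$, and $L^4$ norm $O(1)$ by (A). Its $L^2$ norm is therefore $O(\|\mathcal D\|_u^{c/3})$, whence $\|\mathcal D\|_u\gtrsim\epsilon^C$. This means that $|I(v,g,1_{|x_1|\le C}\,e_\theta)|\gtrsim\epsilon^C$ for some $\theta$. By \eqref{inv} and Lemma \ref{flat}(b), $\|v\|_u\gtrsim\epsilon^C$, which proves the claim.

Finitely many steps give $(X_2)$. The same interpolation between $L^1$ and $L^4$, applied to the function representing $I(f_1,\cdot,f_3)$, gives \eqref{I2}.
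\end{proof}

Theorem \ref{T3} holds for $L$ as well, since $\mathfrak a$ can be expanded into characters and these absorbed into the $f_i$. For $u$ on $U$, let $\|u\|_{\op}$ be the largest norm of the three bilinear forms on $L^2(U)\times L^2(U)$ obtained by placing $u$ in a slot of $L$. We need a version of \eqref{I1} for functions that are bounded only on average.

\begin{lemma}\label{morrey}
There are $A_0,c>0$ with the following property. If $M\ge2$, $\|u\|_\infty\le M$, $2^l\ge M^{A_0}$ and $\E_l|u|\le2$, then $\|u\|_{\op}\lesssim\|u\|_u^c+M^{-1}$.
\end{lemma}

\begin{proof}
Let $\|g\|_2=\|h\|_2=1$ and $\lambda=M^{-C_1}$. As long as $g$ has correlation above $\lambda$ with some chirp, subtract its projection onto that chirp. This gives $g=g'+g''$, where $\|g''\|_2\le1$, $\|g''\|_u\le\lambda$, and $g'$ is a combination of at most $\lambda^{-2}$ chirps with coefficients at most $1$. Do the same for $h$. If $C_1$ is large, \eqref{I2} gives $L(g,h,u)=L(g',h',u)+O(M^{-1})$.

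Join two of the frequencies that occur if their distance is at most $M^{C_2}$. Split $g'=\sum g_\omega$ and $h'=\sum h_\omega$ according to the connected components $\omega$. If $C_2$ is large, \eqref{PP} gives $\sum\|g_\omega\|_2^2+\sum\|h_\omega\|_2^2\lesssim1$. By \eqref{cross}, the terms $L(g_\omega,h_{\omega'},u)$ with $\omega\ne\omega'$ add up to $O(M^{-1})$.

To estimate $L(g_\omega,h_\omega,u)$ we may assume, by \eqref{inv}, that $0\in\omega$. The function representing $L(g_\omega,h_\omega,\cdot)$ is then Lipschitz with constant $O(M^{C_3})$. So we may replace $u$ by its moving average $\tilde u$ over squares of side $2^{-l}$, with an error $O(M^{C_3+1}2^{-l})$. We have $\|\tilde u\|_\infty\lesssim1$. Also $\|\tilde u\|_u\le\|u\|_u$, since translates of chirps are unimodular multiples of chirps. Apply \eqref{I1}, sum in $\omega$, and take $A_0$ large.
\end{proof}

\section{Estimate of $\sum_Q|Q||\Lambda_Q|$}\label{tree}

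Put $\Lambda_Q(f_1,f_2,f_3)=L(f_1\circ A_Q,f_2\circ A_Q,f_3\circ A_Q)$. We carry all notation from $U$ to $Q$ by $A_Q$; in particular, norms on $Q$ are normalized.

\begin{proposition}\label{treeest}
Let $|f_i|\le1$ and $0<\delta_1\le\delta_2\le\delta_3\le1$. Let $\mathcal S$ be a finite set of tiles contained in some $Q_0\in\mathcal S$, with $\int_Q|f_i|\le\delta_i|Q|$ for all $Q\in\mathcal S$ and all $i$. Then
\[
\sum_{Q\in\mathcal S}|Q||\Lambda_Q(f_1,f_2,f_3)|\lesssim\log^2(2/\delta_1)\,(\delta_1\delta_2)^{1/2}\delta_3^c\,|Q_0|.
\]
The same holds with the indices permuted.
\end{proposition}

It suffices to find a set $X$ with $|X|\le|Q_0|/2$ and to bound the sum over the tiles not contained in $X$. We can then repeat the argument below each maximal tile of $\mathcal S$ contained in $X$, and sum a geometric series.

\subsection{Part 1: structured approximations}

Let $\eta_1=c_0\delta_1^{C_0}$, with $c_0$ small and $C_0$ large, and put
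\[
\eta_{n+1}=\eta_n^2,\qquad N_n=\eta_n^{-3},\qquad\epsilon_n=\eta_n^{20},\qquad K_n=\lceil50A_0\log_2(1/\eta_n)\rceil .
\]
We may assume $A_0\geq1$. A \emph{label} is a pair $\alpha=(I_\alpha,\theta_\alpha)$ with $I_\alpha\in\mathcal S$ and $\theta_\alpha\in\R^3$. On a tile $Q\subset I_\alpha$ we write $e_\alpha=e_{\theta_\alpha}$, $P_{\alpha,l}=P_{\theta_\alpha,l}$ and $P_\alpha=P_{\alpha,0}$. There is one version of each operator below for each slot $i$, and it acts on $f_i$. For a finite family $\Sigma$ of such labels define, on $L^2(Q)$,
\[
\Pi_n[\Sigma]=G(G+\epsilon_n)^{-1},\qquad G=\sum_{\alpha\in\Sigma}P_{\alpha,K_n}.
\]
This is a positive contraction, and it acts separately on each subtile of depth $K_n$. So for $|f|\le1$,
\begin{equation}\label{struct}
\Pi_n[\Sigma]f=\sum_{\alpha\in\Sigma}c_\alpha e_\alpha,\qquad|c_\alpha|\le\epsilon_n^{-1},\qquad\E_{K_n}\big|\Pi_n[\Sigma]f\big|^2\le1,
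\end{equation}
where the $c_\alpha$ are constant on those subtiles. Since $P_{\alpha,K_n}\le G$ and $\epsilon_n^2G(G+\epsilon_n)^{-2}\le\epsilon_n$,
\begin{equation}\label{repro}
\|P_{\alpha,K_n}(1-\Pi_n[\Sigma])\|\le\epsilon_n^{1/2}\qquad(\alpha\in\Sigma).
\end{equation}

We construct finite families of labels $\emptyset=\Omega_0\subset\Omega_1\subset\cdots$. Write $\Theta_n(Q)=\{\alpha\in\Omega_n:Q\subset I_\alpha\}$ and $\Pi_n^Q=\Pi_n[\Theta_n(Q)]$, with $\Pi_0^Q=0$. Start from $\Omega_n=\Omega_{n-1}$ and go through $\mathcal S$, larger tiles first. At $Q$, as long as $|\langle f_i-\Pi_n^Qf_i,e_\theta\rangle|>\eta_n$ for some $i$ and $\theta$, add the label $(Q,\theta)$.

Let $R=(G+\epsilon_n)^{-1}$ before such an addition. By (D), the inequality $P_{\theta,K_n}\ge P_{\theta,0}$ and the formula for a rank one perturbation of an inverse, $\langle\Pi_n^Qf_i,f_i\rangle$ increases by at least
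\[
\frac{\epsilon_n|\langle Rf_i,e_\theta\rangle|^2}{1+\langle Re_\theta,e_\theta\rangle}\ge\frac{|\langle\epsilon_nRf_i,e_\theta\rangle|^2}{1+\epsilon_n}\ge\frac{\eta_n^2}2 .
\]
Consider the sum of $|Q|\langle\Pi_n^Qf_i,f_i\rangle$ over $i$ and over all tiles $Q\subset Q_0$ of one generation. It is at most $3|Q_0|$, and by (D) it does not decrease when we pass to the next generation. So the process stops, $\sum_{\alpha\in\Omega_n}|I_\alpha|\lesssim\eta_n^{-2}|Q_0|$, and
\begin{equation}\label{unif}
\|f_i-\Pi_n^Qf_i\|_u\le\eta_n\qquad(Q\in\mathcal S).
\end{equation}

Let $X$ be the set of points that lie in $I_\alpha$ for more than $N_n$ labels $\alpha\in\Omega_n$, for some $n$. Then $|X|\lesssim\sum\eta_n|Q_0|$, so $|X|\le|Q_0|/2$ if $c_0$ is small. Discard all tiles of $\mathcal S$ contained in $X$, and all labels attached to them. This does not change $\Theta_n(Q)$ for the remaining tiles. Every point now lies in $I_\alpha$ for at most $N_n$ labels of $\Omega_n$.

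By \eqref{struct}, \eqref{unif} and Lemma \ref{morrey}, $\|f_i-\Pi_n^Qf_i\|_{\op}\to0$ as $n\to\infty$. Hence, with $\mathbf f=(f_1,f_2,f_3)$,
\begin{equation}\label{tele}
\Lambda_Q(\mathbf f)=\sum_{n\ge1}\big(\Lambda_Q(\Pi_n^Q\mathbf f)-\Lambda_Q(\Pi_{n-1}^Q\mathbf f)\big).
\end{equation}

\subsection{Part 2: clusters}

Fix $n$, and write $\eta,N,K$ for $\eta_n,N_n,K_n$. Let $R=\eta^{-B}$, with $B$ a large constant, and let $K'=\lceil\log_2(NR^2)\rceil\ge K$. For $\alpha,\alpha'\in\Theta_n(Q)$ put $d=d(\alpha,\alpha')=|\theta_\alpha-\theta_{\alpha'}|_Q$. The \emph{clusters} $\omega$ of $Q$ are the connected components of $\Theta_n(Q)$ under the relation $d\le R$. Each has diameter at most $NR$. If $Q$ has depth $k$ in $Q_0$, put
\[
\rho_Q=R^{-1}2^{-k}+\sum_{\alpha,\alpha'\in\Theta_n(Q)}\big(2^{-K'}d\,1_{d\le NR}+d^{-1/4}1_{d>R}\big).
\]
Call a number, vector or operator \emph{negligible} if its norm is $O(\eta^{-C}\rho_Q^{\,c})$ with $c,C$ independent of $B$. We write $\equiv$ for equality up to a negligible term.

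By \eqref{growth}, along the tiles containing a given point, each $d(\alpha,\alpha')$ visits any dyadic range $O(1)$ times. Hence $\sum_{Q\ni x}\rho_Q^{\,c}\lesssim N^2R^{-c/4}$ for $0<c\le1$. We fix $B$ so large that each of the finitely many negligible quantities $\nu_Q$ below satisfies
\begin{equation}\label{negl}
\sum_{Q\ni x}\nu_Q\le\eta\qquad\text{for all }x .
\end{equation}

\begin{lemma}\label{proj}
There are mutually orthogonal projections $J_\omega$ on $L^2(Q)$ such that $J_\omega P_{\alpha,K}\equiv P_{\alpha,K}$ and $P_{\alpha,K'}J_\omega\equiv J_\omega$ for $\alpha\in\omega$.
\end{lemma}

\begin{proof}
Let $J^0_\omega$ be the spectral projection of $G_\omega=\sum_{\alpha\in\omega}P_{\alpha,K}$ for the interval $(\rho_Q^{1/4},\infty)$. Since $P_{\alpha,K}\le G_\omega$, we have $\|(1-J_\omega^0)P_{\alpha,K}\|\le\rho_Q^{1/8}$. Also $J_\omega^0=G_\omega Y$ with $\|Y\|\le\rho_Q^{-1/4}$. So \eqref{PP} gives
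\[
\|(1-P_{\alpha,K'})J_\omega^0\|\lesssim N\rho_Q^{3/4},\qquad\|J_\omega^0J_{\omega'}^0\|\lesssim N^22^K\rho_Q^{1/2}\quad(\omega\ne\omega').
\]
The addition map $V$ from the direct sum of the ranges of the $J_\omega^0$ into $L^2(Q)$ thus satisfies $V^*V\equiv1$. Let $J_\omega$ project onto the image of the $\omega$th summand under the isometry $V(V^*V)^{-1/2}$. Then $J_\omega\equiv J_\omega^0$.
\end{proof}

The next lemma supplies the orthogonality between scales. It says that on most tiles the part of $f_i$ belonging to a cluster is close to a multiple of a single chirp.

\begin{lemma}\label{entropy}
Let $\Sigma$ be $\Omega_n$ or $\Omega_{n-1}$, and let $m_\omega=\#(\omega\cap\Sigma)$. Then
\[
\sum_{Q\in\mathcal S}|Q|\sum_{\omega:\,m_\omega\ge1}\frac1{m_\omega}\sum_{\alpha\in\omega\cap\Sigma}\|J_\omega(1-P_\alpha)f_i\|_2^2\lesssim\log^2(1/\eta)\,\delta_i|Q_0|.
\]
\end{lemma}

\begin{proof}
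Let $\mathcal E_k$ be the conditional expectation on the tiles of depth $k$ in $Q_0$. On $L^2(Q_0)$ put
\[
\mathcal A_k=\sum_{\alpha\in\Sigma,\ \mathrm{depth}(I_\alpha)\le k}1_{I_\alpha}e_\alpha\,\mathcal E_k\,\overline{e_\alpha}.
\]
Then $0\le\mathcal A_k\le\mathcal A_{k+1}\le N$. By (D) the operators $\mathcal L_k=\log(1+\mathcal A_k)$ increase with $k$. Telescoping gives, with unnormalized inner products,
\begin{equation}\label{log}
\sum_{k\ge0}\langle(\mathcal L_{k+K'}-\mathcal L_k)f_i,f_i\rangle\le K'\log(1+N)\,\delta_i|Q_0|.
\end{equation}

Let $Q\in\mathcal S$ have depth $k$. Both $\mathcal A_k$ and $\mathcal A_{k+K'}$ preserve $L^2(Q)$. On this space, by Lemma \ref{proj},
\[
\mathcal A_k\equiv\sum_\omega A_\omega,\qquad A_\omega=\sum_{\alpha\in\omega\cap\Sigma}J_\omega P_\alpha J_\omega\le m_\omega J_\omega ,
\]
and
\[
\mathcal A_{k+K'}\ge\sum_\omega\sum_{\alpha\in\omega\cap\Sigma}P_{\alpha,K'}J_\omega P_{\alpha,K'}\equiv\sum_\omega m_\omega J_\omega .
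\]
On the range of $J_\omega$ the operator $m_\omega J_\omega$ is a scalar. Moreover, $\log(1+m)-\log(1+s)\ge(m-s)/(2m)$ for $m\ge1$ and $0\le s\le m$. So by (D), up to a negligible error,
\[
\mathcal L_{k+K'}-\mathcal L_k\ge\sum_{\omega:\,m_\omega\ge1}\frac1{2m_\omega}\sum_{\alpha\in\omega\cap\Sigma}J_\omega(1-P_\alpha)J_\omega\qquad\text{on }L^2(Q).
\]
Since $J_\omega P_\alpha\equiv P_\alpha J_\omega$, the lemma follows from \eqref{log} and \eqref{negl}.
\end{proof}

Call $\omega$ \emph{old} if it meets $\Omega_{n-1}$. In each cluster choose one label $\alpha$, taken from $\Omega_{n-1}$ if $\omega$ is old, so as to minimize $\sum_iD_i^2/\delta_i$, where $D_i=\|J_\omega(1-P_\alpha)f_i\|_2$. By Lemma \ref{entropy},
\begin{equation}\label{Dsum}
\sum_{Q,\omega}|Q|D_i^2\lesssim\log^2(1/\eta)\,\delta_i|Q_0|\qquad(i=1,2,3).
\end{equation}
Put $\Pi^+_\omega=\Pi_n[\omega]$ and $\Pi_\omega^-=\Pi_{n-1}[\omega\cap\Omega_{n-1}]$, the latter being $0$ unless $\omega$ is old. By Lemma \ref{proj} and (D),
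\begin{equation}\label{block}
\Pi_n^Q\equiv\sum_\omega\Pi_\omega^+,\qquad\Pi_{n-1}^Q\equiv\sum_\omega\Pi_\omega^-,\qquad\Pi_\omega^\pm\equiv\Pi_\omega^\pm J_\omega .
\end{equation}
Let $\zeta=\eta_{n-1}$ for $n\ge2$, and $\zeta=\eta_1$ for $n=1$. Let $\mathfrak b$ be the sum of $\|(1-P_\alpha)\Pi_\omega^\pm P_\alpha\|$ over both signs and the three slots.

\begin{lemma}\label{bsum}
We have $\sum_{Q,\omega}|Q|\,\mathfrak b^2\lesssim\zeta^3|Q_0|$.
\end{lemma}

\begin{proof}
Let $\Pi=G(G+\epsilon_m)^{-1}$ be one of the nonzero operators $\Pi_\omega^\pm$, so that $m\in\{n-1,n\}$ and $\alpha\in\Theta_m(Q)$. We must bound the norm of $z=(1-P_\alpha)(1-\Pi)e_\alpha$. By \eqref{repro}, $\|z\|_2\le\epsilon_m^{1/2}$.

Let $\mu\ge1$ be the number of labels $\alpha'$ in the sum $G$ with $d(\alpha,\alpha')\le1$. By \eqref{PP},
\[
Ge_\alpha=\mu e_\alpha+w,\qquad\|w\|_2\lesssim\sum_{\alpha'\in\Theta_m(Q)}\min(1,\,d,\,2^{K_m}d^{-1/2}).
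\]
Applying $1-\Pi=\epsilon_m(G+\epsilon_m)^{-1}$ to $(G+\epsilon_m)e_\alpha$ gives $\epsilon_me_\alpha=(\mu+\epsilon_m)(1-\Pi)e_\alpha+(1-\Pi)w$. Hence $\|z\|_2\le\|w\|_2$, and so $\|z\|_2^2\le\epsilon_m^{1/2}\|w\|_2$. Now sum over $\alpha$ and over the tiles containing a given point. By \eqref{growth} the result is $O(\epsilon_m^{1/2}N_m^2K_m)=O(\eta_m^3)$.
\end{proof}

\subsection{Part 3: Conclusion}

For each cluster put
\[
v_i^\pm=\Pi_\omega^\pm f_i,\qquad p_i^\pm=P_\alpha v_i^\pm,\qquad w_i^\pm=v_i^\pm-p_i^\pm .
\]
By \eqref{struct} and \eqref{cross}, a term of $\Lambda_Q$ that involves two different clusters is negligible. So by \eqref{block} the $n$th term of \eqref{tele} is, up to a negligible error,
\[
\sum_\omega\big(\Lambda_Q(v_1^+,v_2^+,v_3^+)-\Lambda_Q(v_1^-,v_2^-,v_3^-)\big).
\]
By Lemma \ref{local} all terms with two factors $p_i$ vanish. Thus, for either sign,
\begin{equation}\label{expand}
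\begin{split}
\Lambda_Q(v_1,v_2,v_3)={}&\Lambda_Q(w_1,w_2,w_3)+\Lambda_Q(p_1,w_2,w_3)\\
&+\Lambda_Q(w_1,p_2,w_3)+\Lambda_Q(w_1,w_2,p_3).
\end{split}
\end{equation}
Each $p_i^\pm$ is a multiple of $e_\alpha$ of modulus at most $1$. Writing $f_i=(1-P_\alpha)f_i+P_\alpha f_i$ and using \eqref{block}, we get
\begin{equation}\label{X}
\|w_i^\pm\|_2\le X_i:=D_i+\mathfrak b+\nu_Q,
\end{equation}
where $\nu_Q$ is negligible.

Let $\zeta_i=\delta_i$ if $n=1$, and $\zeta_i=\zeta$ if $n\ge2$. By \eqref{unif} and the bound $\|f_i\|_u\le\delta_i$, we have $\|(\Pi_n^Q-\Pi_{n-1}^Q)f_i\|_u\lesssim\zeta_i$. Any $\theta$ lies within distance $R/2$ of at most one cluster. By \eqref{struct} and \eqref{PP}, the functions $v_i^\pm$ of the remaining clusters have total correlation at most $\eta$ with $e_\theta$, if $B$ is large. Hence $\|v_i^+-v_i^-\|_u\lesssim\zeta_i$ for every cluster.

We apply Lemma \ref{morrey} to $v_i^+-v_i^-$ with $M=2\eta^{-23}$ and $l=K_{\max(n-1,1)}$. Its hypotheses hold by \eqref{struct} and the choice of the $K_n$. We obtain
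\begin{equation}\label{gain}
|p_i^+-p_i^-|\lesssim\zeta_i,\qquad\|w_i^+-w_i^-\|_{\op}\lesssim\zeta_i^c .
\end{equation}

\textbf{The case $n=1$}: Here $v_i^-=0$. By \eqref{expand}--\eqref{gain}, a cluster contributes at most a constant times
\[
\delta_3^cX_1X_2+\delta_1X_2X_3+\delta_2X_1X_3+\delta_3X_1X_2 .
\]
By \eqref{negl}, \eqref{Dsum} and Lemma \ref{bsum}, $\sum_{Q,\omega}|Q|X_i^2\lesssim\log^2(2/\delta_1)\delta_i|Q_0|$. The Cauchy--Schwarz inequality and the ordering of the $\delta_i$ give the bound in Proposition \ref{treeest}.

\textbf{The case $n\ge2$}: Let $Y=\max_iX_i$. Subtract the two versions of \eqref{expand}, changing one slot at a time. By \eqref{gain}, a term is $O(\zeta^cY^2)$ if it contains some $p_i^+-p_i^-$, or if it consists of three factors of type $w$. Every other term has the form $\Lambda_Q(p,w^+-w^-,w)$, up to the order of the slots.

If $\omega$ is not old, then $|p|\lesssim\zeta$, and such a term is $O(\zeta Y^2)$. If $\omega$ is old, then $\alpha\in\Omega_{n-1}$. Let $P'=P_{\alpha,K_{n-1}}$, which commutes with $P_\alpha$. By \eqref{repro}, $\|P'(\Pi_\omega^+-\Pi_\omega^-)\|\le2\zeta$. Splitting $f_i$ as for \eqref{X}, we find
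\[
\|P'(w_i^+-w_i^-)\|_2\le2\zeta D_i+\mathfrak b+\nu_Q .
\]
By \eqref{smooth} with $l=K_{n-1}$, the term is at most a constant times
\[
(\zeta Y+\mathfrak b+\nu_Q)Y\le2\zeta Y^2+\zeta^{-1}(\mathfrak b+\nu_Q)^2 .
\]
Now use \eqref{negl}, \eqref{Dsum}, Lemma \ref{bsum} and $\eta=\zeta^2$. Summed over $Q$ with weights $|Q|$, the $n$th terms of \eqref{tele} contribute $O(\zeta^c\log^2(1/\zeta)|Q_0|)$.

The sum of these bounds over $n\ge2$ is $O(\eta_1^{c/2}|Q_0|)$. This is $O(\delta_1^2|Q_0|)$ if $C_0$ is large, and Proposition \ref{treeest} is proved.

\section{Proof of Theorem \ref{T1}}

Take $(a_1,a_2,a_3)=(-1,-\beta,0)$ and $(p_1,p_2,p_3)=(p,q,r')$. The numbers $s_i=1/p_i$ lie in $(0,1/2)$ and add up to $1$. A truncation of $1/t$ differs from a finite sum of the kernels $2^j\psi(2^jt)$ by a function of bounded $L^1$ norm, which H\"older's inequality disposes of. For $j\ge-J$, Lemma \ref{local} shows that
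\[
\iint\prod_if_i(x+a_i\gamma(t))\,2^j\psi(2^jt)\dd x\dd t
\]
is the average, over $z$ in a tile of generation $-J$, of $\sum_Q|Q|\Lambda_Q(\mathbf f(\cdot+z))$. Here $Q$ runs over the tiles of generation $j$. It therefore suffices to prove
\begin{equation}\label{model}
\sum_{Q\in\mathcal S}|Q||\Lambda_Q(\mathbf f)|\lesssim\prod_i\|f_i\|_{p_i}
\end{equation}
for every finite set $\mathcal S$ of tiles. The principal value is then covered by Fatou's lemma.

Suppose first that $|f_i|\le1_{E_i}$. Sort the tiles by the dyadic numbers $\delta_i\le1$ for which $\delta_i/2<|E_i\cap Q|/|Q|\le\delta_i$; tiles that miss some $E_i$ contribute nothing. The maximal tiles in one class are disjoint, so their total measure is at most
\[
2\min_i|E_i|/\delta_i\le2\prod_i(|E_i|/\delta_i)^{s_i}.
\]
Suppose for instance that $\delta_1\le\delta_2\le\delta_3$. By Proposition \ref{treeest}, the class contributes at most a constant times
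\[
\log^2(2/\delta_1)\Big(\frac{\delta_1}{\delta_3}\Big)^{1/2-s_1}\Big(\frac{\delta_2}{\delta_3}\Big)^{1/2-s_2}\delta_3^c\prod_i|E_i|^{s_i}.
\]
This is summable over the classes, and the other orderings are treated alike.

We have proved \eqref{model} in restricted type form for all exponents in an open subset of the plane $s_1+s_2+s_3=1$. Apply multilinear Marcinkiewicz interpolation \cite[Chapter 3]{Th} to the trilinear forms $\sum_Qu_Q|Q|\Lambda_Q$ with $|u_Q|=1$. This gives \eqref{model} and completes the proof.

\section{Quadratic curves and surfaces}

We prove Theorem \ref{T2}. First let $n=1$, so that $P(t)=ut+vt^2$ with $u,v\in\R^d$ and the kernel is a multiple of $1/t$. Since $1/p+1/q=1/r$, linear changes of variables do not affect the norm of the operator. If $u$ and $v$ are independent, we may thus assume that $P(t)=(t,t^2,0,\dots,0)$. We then apply Theorem \ref{T1} in the first two variables and H\"older's inequality in the others. For $d\ge2$ the dependent case follows by approximation, with $R_1,R_2$ fixed and $f,g$ continuous and compactly supported. The case $d=1$ follows by adding a variable in which $P$ has zero component.

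For general $n$, use polar coordinates and the oddness of $\Omega$. The operator becomes
\[
\frac12\int_{S^{n-1}}\Omega(\vartheta)\int_{R_1<|s|<R_2}f(x-P(s\vartheta))\,g(x-\beta P(s\vartheta))\,\frac{\mathrm{d}s}{s}\dd\vartheta .
\]
The inner operators are uniformly bounded by the case $n=1$, and Minkowski's inequality finishes the proof.

\end{document}
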